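\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Nonlocal problems with a gradient constraint]{Regularity theory for nonlocal problems \\ with a gradient constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Gradient constraint; singular stochastic control; stable operators; free boundary}
\subjclass[2020]{35R35; 47G20; 35B65; 93E20.}

\begin{abstract}
The singular control of a symmetric stable process with a uniformly convex running cost $f$ leads to the equation $\max\{u+Lu-f,\,|\nabla u|-1\}=0$ in $\R^n$, where $L$ is a purely nonlocal operator of order $2s\in(1,2)$. For $n\ge2$ it was not known whether $u$ is $C^2$ (the principle of smooth fit), or whether the free boundary has any regularity, even for $L=(-\Delta)^s$. We answer both questions in every dimension, for kernels that are merely measurable. The solution is $C^{2+s}$, this exponent is sharp at every free boundary point, and the whole free boundary is a $C^{1,\tau}$ hypersurface transversal to $\nabla u$.
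\end{abstract}

\maketitle

\section{Introduction and results}

In singular stochastic control, a randomly moving particle may be displaced at any time, at a price proportional to the displacement. The value function solves an equation with a gradient constraint, and a free boundary separates the region where one waits from the region where one pushes. Two questions are central. The first is whether the value function is $C^2$ across this interface, a property known since \cite{BSW} as \emph{smooth fit}. The second is whether the interface is regular and transversal to the direction of pushing. These are the facts needed to describe the optimal policy as a classical reflection; see the discussion in \cite{DF}.

For Brownian noise, solutions are $C^{1,1}$ by \cite{Eva,Wie,Hyn}. In the plane, and for uniformly convex costs, Soner and Shreve \cite{SS89} proved:

- smooth fit, and

- regularity of the whole free boundary.

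\noindent Problems with a single direction of pushing were treated in \cite{SS91}, and Kruk \cite{Kru} characterized optimal policies in $\R^n$ by a method that bypasses the free boundary. Recently, Chen and Qian \cite{CQ} obtained $C^{2,\alpha}$ solutions and Lipschitz free boundaries near non-corner points for a class of singular control problems in arbitrary dimension. When jumps are added to a nondegenerate diffusion, $W^{2,p}$ estimates are available \cite{MF}. In all these works the leading operator is of second order.

Much less is known for \emph{pure jump} noise. In dimension one, the derivative of the value function solves a double obstacle problem, for which one has the theory of \cite{Sil,CSS,CRS}. In higher dimensions, Safdari \cite{Saf} proved $C^{1,\alpha}$ regularity for nonlocal Dirichlet problems with gradient constraints, by relating them to double obstacle problems. To our knowledge, for $n\geq2$ neither smooth fit nor any regularity of the free boundary was known, even for the fractional Laplacian.

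There are two difficulties. First, the constraint provides no obstacle that is known in advance. We shall see that $1-|\nabla u|^2$ does solve a nonlocal obstacle problem, but its right hand side depends on $u$ and is at first only H\"older continuous. Second, the theory of nonlocal obstacle problems gives smoothness of the free boundary only near regular points, and in general there may be no such points; see \cite[Section 4.6]{FR}.

In this paper we overcome both difficulties, starting from the approach to obstacle problems of Figalli, Ros-Oton, and Serra \cite{FRS}. We work with the stable operators
\begin{equation}\label{L}
L\phi(x)=\frac12\int_{\R^n}\big(2\phi(x)-\phi(x+h)-\phi(x-h)\big)K(h)\,dh,\qquad s\in(\tfrac12,1),
\end{equation}
where $K$ is measurable, even, homogeneous of degree $-n-2s$, and
\begin{equation}\label{K}
0<\lambda|h|^{-n-2s}\le K(h)\le\Lambda|h|^{-n-2s}.
\end{equation}

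\subsection{Main result}

We consider
\begin{equation}\label{eq}
\max\big\{u+Lu-f,\ |\nabla u|-1\big\}=0\quad\text{in }\R^n,\qquad u-|x|\in L^\infty(\R^n),
\end{equation}
with a running cost $f\in C^{1,1}$ such that
\begin{equation}\label{f}
0<c_\circ{\rm Id}\le D^2f\le C_\circ{\rm Id}.
\end{equation}
This is the dynamic programming equation for the minimization of
\[
\mathbb E\Big[\int_0^\infty e^{-t}f(x+Z_t+\xi_t)\,dt+\int_{[0,\infty)}e^{-t}\,d|\xi|_t\Big]
\]
over controls $\xi$ of bounded variation, where $Z$ is the stable process generated by $-L$. Problem \eqref{eq} has exactly one solution with Lipschitz gradient, and this solution is convex (Proposition \ref{exist}). We denote the waiting and pushing regions by
\[
\Omega:=\{|\nabla u|<1\}\qquad\text{and}\qquad\Sigma:=\{|\nabla u|=1\}.
\]
A constant is \emph{universal} if it depends only on $n$, $s$, $\lambda$, $\Lambda$, $c_\circ$, and $C_\circ$.

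Our main estimate bounds the gradient of $|\nabla u|^2$ by the smallest eigenvalue of $D^2u$.

\begin{thm}[Quantitative estimate]\label{main}
Let $L$ be as in \eqref{L}-\eqref{K}, let $f$ satisfy \eqref{f}, and let $u$ be the solution of \eqref{eq}. Then $u\in C^2(\R^n)$, and
\[
\big|\nabla|\nabla u|^2\big|\le C\,\partial_{\xi\xi}u\quad\text{in }\R^n,\qquad\text{for all }\xi\in\mathbb S^{n-1},
\]
with $C$ universal.
\end{thm}

\begin{rem}[On the range of $s$]
If $s\le\frac12$, then $Lu\equiv-\infty$ for every convex $u$ with $u-|x|$ bounded. Thus $s>\frac12$ is the whole range in which \eqref{eq} makes sense.
\end{rem}

\subsection{Regularity of the free boundary}

Choosing $\xi$ parallel to $\nabla u$ in Theorem \ref{main} shows that the level sets of $|\nabla u|$ are uniformly transversal to $\nabla u$. This leads to the following.

\begin{cor}[Regularity of the free boundary]\label{cor-fb}
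In the setting of Theorem \ref{main}, the set $\Omega$ is bounded, and $\nabla u$ maps it diffeomorphically onto $B_1$. Its boundary is a $C^{1,\tau}$ hypersurface, and the outer unit normal $\nu$ satisfies
\[
\nabla u\cdot\nu\ge c\quad\text{on }\partial\Omega.
\]
The constants $\tau>0$ and $c>0$ are universal.
\end{cor}

\subsection{Optimal regularity estimates}

We also determine the exact order of the smooth fit.

\begin{cor}[$C^{2+s}$ regularity]\label{cor-opt}
In the setting of Theorem \ref{main}, we have $\|\nabla u\|_{C^{1+s}(\R^n)}\le C$ and
\[
C^{-1}\dist(x,\Sigma)^{1+s}\le1-|\nabla u(x)|\le C\dist(x,\Sigma)^{1+s}\qquad\text{for all }x\in\Omega,
\]
with $C$ depending on $L$ and $f$. In particular, for any $\eps>0$, $u$ is not $C^{2+s+\eps}$ in any neighborhood of any free boundary point.
\end{cor}

Hence there are no degenerate points. We do not address higher regularity of $\partial\Omega$, or the construction of the reflected process.

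\subsection{The method}

The idea that we take from \cite{FRS}, which builds on \cite{CRS}, is that almost-convexity can replace monotonicity formulas. By compactness, an almost-convex solution of an obstacle problem is close to a convex global one, and the boundary Harnack inequality forces the latter to be one-dimensional. This gives a growth estimate that is \emph{uniform over all free boundary points}, regular or not. We carry this out for $v=\frac12(1-|\nabla u|^2)$, which is almost convex only in a weak sense, and obtain $v\in C^{1+s-\eps}$.

Since $1+s>2s$, this estimate has room to spare, and the new part of the proof turns this room into an iteration. If the right hand side of the obstacle problem is $C^\beta$, then the flow of $-\nabla u$ carries a point at distance $r$ from $\Omega$ into $\Omega$ in time at most $r^{\beta-\eps}$. This improves the regularity of $u$, and therefore that of the right hand side, by almost $1-s$ derivatives. After finitely many rounds the right hand side is Lipschitz, and Theorem \ref{main} follows.

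The use of the gradient flow and of an obstacle problem for $|\nabla u|^2$ goes back to \cite{SS89}. The comparison of mixed second derivatives with a pure one is in the spirit of \cite{SS91}.

\subsection{Organization of the paper}

Section \ref{sec2} derives the obstacle problem for $v$, and Section \ref{sec3} proves the almost-optimal regularity of $v$. Section \ref{sec4} contains the iteration and the proof of Theorem \ref{main}. Corollaries \ref{cor-fb} and \ref{cor-opt} are proved in Section \ref{sec5}. Existence and uniqueness are treated in the Appendix.

\section{An obstacle problem for the gradient}\label{sec2}

In this section we show that $1-|\nabla u|^2$ solves a nonlocal obstacle problem, and we relate it to the flow of $\nabla u$.

\subsection{Notation and linear estimates}

We write
\[
\delta_h\phi(x):=\phi(x+h)-\phi(x),\qquad\delta_h^2\phi(x):=\phi(x+h)+\phi(x-h)-2\phi(x).
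\]
We say that $L\phi(x)$ \emph{exists} if the integral in \eqref{L} converges absolutely. The convolution semigroup generated by $-L$ is denoted by $P_t$. For $\sigma\in(1,2)$ and $\phi$ bounded and continuous, each of the bounds
\begin{equation}\label{zyg}
\|\delta_h^2\phi\|_{L^\infty}\le C|h|^\sigma,\qquad\|\delta_h^2\delta_h\phi\|_{L^\infty}\le C|h|^\sigma\qquad(|h|\le1)
\end{equation}
is equivalent to $\phi\in C^\sigma(\R^n)$, with comparable norms \cite[Section 2.5]{Tri}.

\begin{lem}[{\cite[Theorem 1.1]{RS16}}]\label{interior}
Let $L\phi=F$ in $B_r$ in the sense of distributions.
\begin{itemize}
\item[(i)] If $|\phi(x)|\le M(1+|x|/r)^s$ in $\R^n$, then
\[
r\|\nabla\phi\|_{L^\infty(B_{r/2})}+r^{2s}[\nabla\phi]_{C^{2s-1}(B_{r/2})}\le C\big(M+r^{2s}\|F\|_{L^\infty(B_r)}\big).
\]
\item[(ii)] If $\gamma\in(0,1)$ and $2s+\gamma\ne2$, then
\[
\|\phi\|_{C^{2s+\gamma}(B_{r/2})}\le C_{r,\gamma}\big(\|\phi\|_{C^\gamma(\R^n)}+\|F\|_{C^\gamma(B_r)}\big).
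\]
\end{itemize}
\end{lem}

Part (i) reduces to the case of bounded $\phi$ by cutting off $\phi$ outside $B_{2r}$ and using \eqref{K}.

After a translation and the addition of a constant, we assume that $\min f=f(0)=0$. By Proposition \ref{exist},
\begin{equation}\label{basic}
|\nabla u|\le1,\qquad0\le D^2u\le C_\circ{\rm Id},\qquad\big|u-|x|\big|\le C.
\end{equation}
Thus $|\delta_h^2u|\le C\min\{|h|^2,|h|\}$, and $Lu$ is bounded and continuous. In $\Omega$ we have $\frac{c_\circ}2|x|^2\le f=u+Lu\le|x|+C$, so $\Omega\subset B_{R_\circ}$ with $R_\circ$ universal. Also $\Omega\neq\emptyset$, because $u$ has a minimum. We set
\[
p:=\nabla u,\qquad v:=\tfrac12(1-|p|^2),\qquad g:=f-u-Lu,
\]
\[
\Gamma(x):=\frac12\int_{\R^n}|\delta_hp(x)|^2K(h)\,dh,\qquad b:=p\cdot\nabla f-|p|^2-\Gamma,
\]
and
\[
d(x):=\dist(x,\Sigma),\qquad\bar d(x):=\dist(x,\Omega).
\]
The function $v$ is Lipschitz, $0\le v\le\frac12$, and $\{v>0\}=\Omega$. The function $g$ is continuous and nonnegative, and it vanishes in $\overline\Omega$.

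\begin{lem}\label{lem-b}
Let $\alpha\in[0,1)$ with $\gamma:=2+\alpha-2s\ne1$. If $\alpha>0$, assume that $\|p\|_{C^{1+\alpha}(\R^n)}\le A$. Then
\[
|b(x)-b(x')|\le C|x-x'|^{\min\{\gamma,1\}}\qquad\text{for }x,x'\in B_{R_\circ+2},
\]
where $C$ depends only on $\alpha$, $A$, and universal constants. In particular, $b$ is always $C^{2-2s}$ in $B_{R_\circ+2}$, with a universal bound.
\end{lem}

\begin{proof}
Only $\Gamma$ needs attention. We have $|\delta_hp|\le C\min\{|h|,1\}$ and
\[
|\delta_k\delta_hp|\le C\min\big\{|h||k|^\alpha,\ |k||h|^\alpha,\ |k|\big\}.
\]
Hence, for $|k|\le1$,
\[
|\delta_k\Gamma|\le C|k|^\alpha\int_0^{|k|}t^{1-2s}\,dt+C|k|\int_{|k|}^1t^{\alpha-2s}\,dt+C|k|\le C|k|^{\min\{\gamma,1\}}.\qedhere
\]
\end{proof}

\subsection{The gradient flow}

Let $\Phi_t$ be the flow of the Lipschitz vector field $-p$.

\begin{lem}\label{flow}
For $t\ge0$, the map $\Phi_t$ is $1$-Lipschitz and $\Phi_t(\Omega)\subset\Omega$. In particular, $\bar d\circ\Phi_t\le\bar d$. Moreover, for every $y\in\Sigma$:
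\begin{itemize}
\item[(i)] $u(y+tp(y))=u(y)+t$ and $p(y+tp(y))=p(y)$ for all $t\ge0$.
\item[(ii)] The set $\{t\ge0:\Phi_ty\in\Sigma\}$ is a compact interval $[0,\ell(y)]$. For $t$ in this interval,
\[
\Phi_ty=y-tp(y)\qquad\text{and}\qquad p(\Phi_ty)=p(y).
\]
Furthermore, $\Phi_{\ell(y)}y\in\partial\Omega$.
\end{itemize}
\end{lem}

\begin{proof}
The flow is $1$-Lipschitz because $p$ is monotone. For $y\in\Sigma$, convexity gives $u(y+tp(y))\ge u(y)+t$. Together with $|p|\le1$, this yields (i). By (i), the flow of $p$ preserves $\Sigma$, and so the flow of $-p$ preserves $\Omega$. Hence the set in (ii) is a closed interval. It is bounded, since on it $u(\Phi_ty)$ decreases at unit rate, while $u$ is bounded below. The point $\Phi_{\ell(y)}y\in\Sigma$ is a limit of points of $\Omega$, and (i) applied at this point gives the remaining claims.
\end{proof}

\subsection{The equation for $v$}

\begin{prop}\label{obst}
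The quantity $Lv$ exists at every point, and $\mu:=Lv+b$ satisfies
\[
\mu\ge0\quad\text{in }\R^n,\qquad\mu=0\quad\text{in }\Omega=\{v>0\}.
\]
Moreover,
\begin{equation}\label{g-int}
g(y)=\int_0^{\ell(y)}\mu(\Phi_ty)\,dt\qquad\text{for all }y\in\Sigma.
\end{equation}
\end{prop}

\begin{proof}
In $\Omega$ we have $Lp=\nabla f-p$ in the sense of distributions. By Lemma \ref{interior}(ii), $p\in C^2(\Omega)$ and the equation holds pointwise. From
\[
\delta_h^2\big(\tfrac12|p|^2\big)=p\cdot\delta_h^2p+\tfrac12|\delta_hp|^2+\tfrac12|\delta_{-h}p|^2
\]
we obtain $Lv=-p\cdot Lp+\Gamma=-b$ in $\Omega$.

Every point of $\Sigma$ lies on a ray $\{z+t\theta:t\ge0\}$ with $z\in\partial\Omega$ and $\theta=p(z)$. Let $G(t):=g(z+t\theta)$. By Lemma \ref{flow}(i),
\[
G(t)=f(z+t\theta)-u(z)-t+\frac12\int\big(u(z+t\theta+h)+u(z+t\theta-h)-2u(z)-2t\big)K(h)\,dh.
\]
Thus $G$ is convex on $[0,\infty)$. Since $G\ge0=G(0)$, its right derivative $G'_+$ is finite and nonnegative. By monotone convergence, at $y=z+t\theta$ we have
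\[
G'_+(t)=\theta\cdot\nabla f(y)-1-\int\big(1-\theta\cdot p(y+h)\big)K(h)\,dh.
\]
Now $\theta=p(y)$ is a unit vector, so $1-\theta\cdot p(y+h)=\frac12|\delta_hp(y)|^2+v(y+h)$. Therefore
\[
0\le G'_+(t)=b(y)-\int v(y+h)K(h)\,dh.
\]
As $v\ge0=v(y)$, this says that $Lv(y)$ exists and that $\mu(y)=G_+'(t)\ge0$. Integrating along the ray gives \eqref{g-int}.
\end{proof}

We record a consequence. If $x\in\Omega$, then $L\delta_hv(x)=\mu(x+h)-\delta_hb(x)$, so that
\begin{equation}\label{incr}
L\delta_hv\ge-|\delta_hb|\quad\text{in }\Omega,\qquad\delta_hv\ge0\quad\text{in }\Sigma.
\end{equation}

\section{Almost-optimal regularity for the obstacle problem}\label{sec3}

Here we prove the following estimate, which holds at all free boundary points.

\begin{prop}\label{almost}
For every $\sigma\in(2s,1+s)$ we have
\[
v\le Cd^\sigma\quad\text{in }\R^n,\qquad\mu\le C\bar d^{\,\sigma-2s}\quad\text{in }\{\bar d\le1\},
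\]
with $C$ depending only on $\sigma$ and universal constants.
\end{prop}

The proof follows the scheme of \cite[Corollary 2.13]{FRS}. That result does not apply as it stands, because $b$ is not yet known to be Lipschitz, nor $v$ to be semiconvex. (For smooth kernels, rough data are also treated in \cite{RTW}.) The main tool is the classification of convex global solutions from \cite{CRS} and \cite[Proposition 2.7]{FRS}. We quote it in the form given in \cite[Theorem 1.2]{RW23}.

\begin{thm}\label{class}
Let $V\ge0$ be convex in $\R^n$, with $0\in\partial\{V>0\}$ and $\|\nabla V\|_{L^\infty(B_R)}\le CR^s$ for $R\ge1$. Assume that, in the sense of distributions,
\[
L(\nabla V)=0\quad\text{and}\quad L\delta_hV\ge0\qquad\text{in }\{V>0\},\quad\text{for all }h\in\R^n.
\]
Then $V=\kappa(x\cdot e)_+^{1+s}$ for some $\kappa\ge0$ and $e\in\mathbb S^{n-1}$.
\end{thm}

The next lemma is our substitute for semiconvexity.

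\begin{lem}\label{convex}
Let $\sigma\in(2s,2)$. Then $\delta_h^2v\ge-C|h|^\sigma$ for all $h$. Moreover, $v\in C^1(\R^n)$, the function $Lv$ is locally bounded and agrees with the distributional one, and
\begin{equation}\label{grad}
|\nabla v(x)|\le C\Big(R^{-1}\sup_{B_{2R}(x)}v+R^{\sigma-1}\Big)\qquad\text{for all }x\in\R^n,\ R>0.
\end{equation}
The constants depend only on $\sigma$ and universal constants.
\end{lem}

\begin{proof}
Since $v$ is bounded, we may assume that $|h|\le1$. Take $\chi\in C_c^\infty(B_{R_\circ+2})$ with $\chi=1$ in $B_{R_\circ+1}$, and let
\[
\psi:=\int_0^\infty e^{-t}P_t(\chi b-v)\,dt,\qquad\text{so that}\qquad\psi+L\psi=\chi b-v.
\]
By Lemma \ref{lem-b}, both $\chi b-v$ and $\psi$ are bounded in $C^{2-2s}(\R^n)$. By Lemma \ref{interior}(ii), $\psi$ is bounded in $C^\sigma(\R^n)$. Thus $M:=\|\delta_h^2\psi\|_{L^\infty}\le C|h|^\sigma$.

The function $U:=v+\psi$ satisfies $U+LU=\mu$ in $B_{R_\circ+1}$, and $\delta_h^2U\ge-M$ in $\Sigma$. Suppose that $\inf\delta_h^2U<-M$. Then the infimum is attained at some $x\in\Omega$, and
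\[
0>(1+L)\delta_h^2U(x)=\mu(x+h)+\mu(x-h)\ge0,
\]
which is absurd. Hence $\delta_h^2U\ge-M$, and $\delta_h^2v\ge-2M$.

It follows that $\int(\delta_h^2v)_-K\,dh\le C$. We also know that $\int\delta_h^2v\,K\,dh=-2Lv\le2b$. So $\int|\delta_h^2v|K\,dh$ is locally bounded. By Fubini's theorem, $Lv$ is the distributional one, and then $v\in C^1$ by Lemma \ref{interior}(i).

Finally, $2\delta_hv(x)=\delta_{2h}v(x)-\delta_h^2v(x+h)$, which gives
\[
\frac{\delta_hv(x)}{|h|}\le\frac{\delta_{2h}v(x)}{2|h|}+C|h|^{\sigma-1}.
\]
We iterate this until $2^j|h|\in[R,2R)$, and then let $h\to0$ in the direction of $\nabla v(x)$. This proves \eqref{grad}.
\end{proof}

We also need to convert the growth of $v$ into the decay of $\mu$.

\begin{lem}\label{mu}
Let $\sigma\in(2s,1+s]$, and assume that $|\nabla v|\le Ad^{\sigma-1}$ in $\R^n$. Then $\mu\le C\bar d^{\,\sigma-2s}$ in $\{\bar d\le1\}$, with $C$ depending only on $\sigma$, $A$, and universal constants.
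\end{lem}

\begin{proof}
Fix $x\in\R^n$ and $0<|h|\le1$, and let $\phi:=\delta_hv$ and $r:=d(x)/2$. We claim that $|\delta_h^2\phi(x)|\le C|h|^\sigma$.

If $r\le4|h|$, this is immediate from the bound on $\nabla v$. If $r>4|h|$, then
\[
|L\phi|=|\delta_hb|\le C|h|^{2-2s}\quad\text{in }B_r(x),\qquad|\phi(y)|\le C|h|\big(r+|y-x|\big)^{\sigma-1}\quad\text{in }\R^n.
\]
By Lemma \ref{interior}(i),
\[
[\nabla\phi]_{C^{2s-1}(B_{r/2}(x))}\le C\big(|h|r^{\sigma-1-2s}+|h|^{2-2s}\big)\le C|h|^{\sigma-2s},
\]
and the claim follows.

By \eqref{zyg}, $v\in C^\sigma(\R^n)$, and hence $Lv\in C^{\sigma-2s}(\R^n)$. So $\mu=Lv+b$ is $C^{\sigma-2s}$ in $B_{R_\circ+2}$. As it vanishes in $\Omega$, the lemma is proved.
\end{proof}

\begin{proof}[Proof of Proposition \ref{almost}]
It suffices to show that $v\le Cd^\sigma$. Indeed, \eqref{grad} with $R=d(x)$ then gives $|\nabla v|\le Cd^{\sigma-1}$ (note that $\nabla v=0$ in $\Sigma$), and Lemma \ref{mu} applies.

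Let $S(r)\le\frac12$ be the supremum of $v(x)$ over all points with $d(x)\le r$, and over all $K$ and $f$ satisfying our assumptions with the given constants. Define the nonincreasing function
\[
\vartheta(\rho):=\sup_{r\ge\rho}r^{-\sigma}S(r)<\infty,
\]
and suppose that $\vartheta(\rho)\to\infty$ as $\rho\to0$. Choose $r_j\ge1/j$ with $r_j^{-\sigma}S(r_j)\ge\frac34\vartheta(1/j)$. Then $r_j\to0$ and $\vartheta(r_j)\to\infty$. Moreover, there are data $K_j$, $f_j$, and zeros $z_j$ of the corresponding functions $v_j$, such that
\[
V_j(x):=\frac{v_j(z_j+r_jx)}{\vartheta(r_j)r_j^\sigma}
\]
satisfies
\[
V_j(0)=0,\qquad\sup_{B_1}V_j\ge\tfrac12,\qquad0\le V_j\le R^\sigma\ \text{ in }B_R\quad\text{for all }R\ge1.
\]
By Lemma \ref{convex},
\[
\delta_h^2V_j\ge-\frac{C|h|^\sigma}{\vartheta(r_j)},\qquad\|\nabla V_j\|_{L^\infty(B_R)}\le CR^{\sigma-1}\quad\text{for all }R\ge1.
\]
By \eqref{incr} and Lemma \ref{lem-b}, if $r_j|h|\le1$ then
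\[
L_j\delta_hV_j\ge-\frac{Cr_j^{2-\sigma}|h|^{2-2s}}{\vartheta(r_j)}\quad\text{in }\{V_j>0\}.
\]

Along a subsequence, $V_j$ converges locally uniformly to a convex function $V\not\equiv0$, with $V(0)=0$ and the same growth bounds. We may also assume that $K_j\to K$ weakly-$*$ in $L^\infty(\mathbb S^{n-1})$. For $\eta\in C_c^\infty$ we then have $L_j\eta\to L\eta$ pointwise, with $|L_j\eta|\le C(1+|x|)^{-n-2s}$. Since $|\delta_hV_j|\le C_h(1+|x|)^{\sigma-1}$, we can pass to the limit and get $L\delta_hV\ge0$ in $\{V>0\}$. Taking $h=\pm te_i$, dividing by $t$, and letting $t\downarrow0$, we also get $L(\nabla V)=0$ there.

By Theorem \ref{class}, a translate of $V$ equals $\kappa(x\cdot e)_+^{1+s}$ with $\kappa>0$. This contradicts $V\le R^\sigma$ in $B_R$, because $\sigma<1+s$.
\end{proof}

\section{Proof of the main result}\label{sec4}

This section is devoted to Theorem \ref{main}. We show that regularity of $b$ bounds the length $\ell$, and that decay of $g$ gives regularity of $u$. We then iterate these two facts.

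\subsection{Comparison with the Hessian}

Recall that $u\in C^3(\Omega)$. For $x\in\Omega$, let $m(x)\ge0$ be the smallest eigenvalue of $D^2u(x)$. Since $\nabla v=-D^2u\,p$, we have
\begin{equation}\label{w}
-p\cdot\nabla v=D^2u\,p\cdot p\ge|p|^2m\quad\text{in }\Omega.
\end{equation}
The uniform convexity of $f$ makes $m$ a barrier, with no assumption on the geometry of $\Omega$.

\begin{lem}\label{comp}
Let $\phi$ be bounded and continuous, with $\phi\le0$ in $\Sigma$. Assume that $L\phi$ exists in $\Omega$, and that $\phi+L\phi\le M$ there, with $M\ge0$. Then $c_\circ\phi\le Mm$ in $\Omega$.
\end{lem}

\begin{proof}
Let $\eta>0$. The set $E:=\{\phi\ge\eta\}$ is a compact subset of $\Omega$. For $0<|h|<\dist(E,\Sigma)$, the function $Z:=\delta_h^2u/|h|^2\ge0$ satisfies
\[
Z+LZ=\delta_h^2f/|h|^2\ge c_\circ\quad\text{in }E.
\]
Thus $\Psi:=\phi-\eta-(M/c_\circ)Z$ is negative outside $E$, and $\Psi+L\Psi<0$ in $E$. So $\Psi$ cannot have a positive maximum, and $\Psi\le0$. Now take $h=t\xi$ with $|\xi|=1$, and let first $t\to0$ and then $\eta\to0$.
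\end{proof}

We use this lemma in two ways. Fix $\zeta\in C_c^\infty(B_1)$ with $\zeta(0)=1$. Given $x\in\Omega$, the choice $\phi=d(x)^{2s}\zeta\big((\cdot-x)/d(x)\big)$ gives
\begin{equation}\label{m-low}
m\ge cd^{2s}\quad\text{in }\Omega.
\end{equation}
Next, assume that for some $\beta\in(0,1]$
\begin{equation}\label{Hb}
|b(x)-b(x')|\le A|x-x'|^\beta\qquad\text{for }x,x'\in B_{R_\circ+2}.
\end{equation}
By \eqref{incr} and the Lipschitz bound on $v$, the choice $\phi=-\delta_kv$ gives
\begin{equation}\label{v-m}
v(x)-v(x+k)\le C(1+A)|k|^\beta m(x)\qquad\text{for }x\in\Omega,\ |k|\le1.
\end{equation}

\subsection{The length of the rays}

From now on we fix
\[
\eps:=\frac{1-s}4,\qquad\sigma:=2s+3\eps<1+s.
\]

\begin{prop}\label{rays}
Assume \eqref{Hb} with $\beta\in[2-2s,1)$. Then $g\le C\bar d^{\,\beta+2\eps}$ in $\{\bar d\le1\}$, with $C$ depending only on $A$ and universal constants.
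\end{prop}

\begin{proof}
As $g$ is bounded in $\{\bar d\le1\}$, we only need to consider $y\in\Sigma$ with $\bar d(y)<r\le r_\circ$, where $r_\circ$ is small and universal. Pick $x\in\Omega$ with $|x-y|<r$. For $t\in[0,\ell(y)]$, Lemma \ref{flow} gives
\[
x_t:=\Phi_tx\in\Omega,\qquad y_t:=\Phi_ty\in\Sigma,\qquad|x_t-y_t|<r.
\]
Let $V(t):=v(x_t)>0$. Since $V\le Cr$, we have $|p(x_t)|^2\ge\frac12$ if $r_\circ$ is small. By \eqref{w},
\[
V'(t)\ge\tfrac12m(x_t).
\]

We have two lower bounds for $m(x_t)$. By \eqref{v-m} with $k=y_t-x_t$,
\[
m(x_t)\ge cr^{-\beta}V(t).
\]
By \eqref{m-low} and Proposition \ref{almost},
\[
m(x_t)\ge cV(t)^{1-\kappa},\qquad\kappa:=1-\frac{2s}\sigma>0.
\]
Take their geometric mean with weights $1-\eta$ and $\eta$, where $\eta:=\eps/\beta\in(0,1)$. We get $V'\ge cr^{\eps-\beta}V^{1-\eta\kappa}$, that is,
\[
\frac d{dt}V^{\eta\kappa}\ge cr^{\eps-\beta}\quad\text{on }[0,\ell(y)].
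\]
Since $0<V\le1$, this forces $\ell(y)\le Cr^{\beta-\eps}$.

Finally, $\bar d(y_t)<r$, so $\mu(y_t)\le Cr^{3\eps}$ by Proposition \ref{almost}. Then \eqref{g-int} yields $g(y)\le Cr^{\beta+2\eps}$, and we let $r\downarrow\bar d(y)$.
\end{proof}

\subsection{From the decay of $g$ to the regularity of $u$}

The decay of $g$ says nothing about its oscillation inside $\Sigma$, so Schauder estimates do not apply directly. We compensate for this by showing that second differences of $p$ do not grow along the rays. Set
\[
\Theta(r):=\sup\big\{|\delta_h^2p(x)|:\ x\in\R^n,\ |h|\le r\big\}\le4.
\]

\begin{lem}\label{transport}
For every $r>0$,
\[
\Theta(r)=\sup\big\{|\delta_h^2p(x)|:\ \bar d(x)\le r,\ |h|\le r\big\}.
\]
\end{lem}

\begin{proof}
Let $|h|\le r$ and $\bar d(y)>r$, so that $y$ and $y\pm h$ belong to $\Sigma$. Let $t$ be the smallest of the three numbers $\ell(y)$, $\ell(y\pm h)$, and define
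\[
z_0:=\Phi_ty,\qquad z_\pm:=\Phi_t(y\pm h),\qquad x:=\frac{z_++z_-}2,\qquad k:=\frac{z_+-z_-}2.
\]
Since $\Phi_t$ is $1$-Lipschitz, $|k|\le r$ and the three points $z_0,z_\pm$ lie in $\overline{B_r(x)}$. One of them is on $\partial\Omega$, so $\bar d(x)\le r$.

Let $D:=\delta_h^2p(y)$. By Lemma \ref{flow}(ii),
\[
x-z_0=-\frac t2D,\qquad D=p(z_+)+p(z_-)-2p(z_0)=\delta_k^2p(x)+2\big(p(x)-p(z_0)\big).
\]
The first identity and the monotonicity of $p$ give $(p(x)-p(z_0))\cdot D\le0$. Multiplying the second identity by $D$, we conclude that $|D|\le|\delta_k^2p(x)|$.
\end{proof}

\begin{prop}\label{schauder}
Let $\alpha\in(0,1)$ and $\gamma:=2+\alpha-2s$. Assume that $g\le A\bar d^{\,\gamma}$ in $\{\bar d\le1\}$. Then $\|p\|_{C^{1+\alpha}(\R^n)}\le C$, with $C$ depending only on $\alpha$, $A$, and universal constants.
\end{prop}

\begin{proof}
Let $N\ge2$ be a number to be fixed below. Let $r\le1/(N+3)$, $|h|\le r$, and $\bar d(x)\le r$. Consider
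\[
\phi_\pm:=\delta_{\pm h}\delta_h^2u,\qquad\text{which satisfy}\qquad L\phi_\pm=-\phi_\pm+\delta_{\pm h}\delta_h^2(f-g).
\]
In all of $\R^n$ we have $|\phi_\pm|\le r\Theta(r)$, and also $|\phi_\pm|+|\delta_{\pm h}\delta_h^2f|\le Cr^2$. In $B_{(N+2)r}(x)$ we have $0\le g\le C(Nr)^\gamma$. Since $\gamma<2$, it follows that $|L\phi_\pm|\le C(Nr)^\gamma$ in $B_{Nr}(x)$. By Lemma \ref{interior}(i),
\[
|\nabla\phi_\pm(x)|\le\frac CN\Theta(r)+C(Nr)^{1+\alpha},
\]
with $C$ independent of $N$. On the other hand,
\[
\nabla\phi_++\nabla\phi_-=\delta_h^2\delta_h^2p=\delta_{2h}^2p-4\delta_h^2p.
\]
We take the supremum over $x$ and $h$, and use Lemma \ref{transport}:
\[
4\Theta(r)\le\Theta(2r)+\frac CN\Theta(r)+C(Nr)^{1+\alpha}.
\]
Pick $\alpha'\in(\alpha,1)$, and fix $N$ so large that $4-C/N\ge2^{1+\alpha'}$. Then
\[
\Theta(r)\le2^{-1-\alpha'}\Theta(2r)+Cr^{1+\alpha}\qquad\text{for }r\le\frac1{N+3}.
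\]
Since $\Theta\le4$ and $\alpha'>\alpha$, iterating gives $\Theta(r)\le Cr^{1+\alpha}$. We conclude by \eqref{zyg}.
\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{lem-b}, \eqref{Hb} holds with $\beta=2-2s$ and a universal constant.

Suppose that \eqref{Hb} holds for some $\beta\in[2-2s,1)$. Choose $\gamma\in[\beta+\eps,\beta+2\eps]$ with $\gamma\ne1$, and let $\alpha:=\gamma+2s-2$. Then
\[
0<\alpha<2s-1+2\eps<1.
\]
By Proposition \ref{rays}, $g\le C\bar d^{\,\gamma}$ in $\{\bar d\le1\}$. By Proposition \ref{schauder}, $p\in C^{1+\alpha}(\R^n)$. By Lemma \ref{lem-b}, \eqref{Hb} holds with exponent $\min\{\gamma,1\}$.

Each round raises the exponent by at least $\eps$, until it reaches $1$. Hence, after a universal number of rounds, $u\in C^2(\R^n)$ and \eqref{Hb} holds with $\beta=1$ and $A$ universal. Dividing \eqref{v-m} by $|k|$ and letting $k\to0$, we obtain
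\begin{equation}\label{key}
|\nabla v|\le Cm\quad\text{in }\Omega.
\end{equation}
In $\Sigma$ we have $\nabla v=0$ and $D^2u\ge0$. Since $\nabla|\nabla u|^2=-2\nabla v$, the theorem follows.
\end{proof}

\section{The free boundary and the optimal regularity}\label{sec5}

We now deduce the two corollaries. We use the boundary Harnack inequality of \cite{RS19}, as stated in \cite[Theorem 2.4]{FRS}.

\begin{thm}\label{BH}
Let $D$ be a Lipschitz subgraph in $B_1$, with $0\in\partial D$. There are $\eta,\tau,C>0$, depending only on $n$, $s$, $\lambda$, $\Lambda$, and the Lipschitz constant, with the following property. Let $w_1,w_2\ge0$ in $\R^n$ be viscosity solutions of
\[
|Lw_i|\le\eta\ \text{ in }D\cap B_1,\qquad w_i=0\ \text{ in }B_1\setminus D,\qquad\text{with}\quad\int_{\R^n}\frac{w_i(x)\,dx}{1+|x|^{n+2s}}=1.
\]
Then $\|w_1/w_2\|_{C^\tau(\overline D\cap B_{1/2})}\le C$.
\end{thm}

\begin{proof}[Proof of Corollary \ref{cor-fb}]
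We already know that $\Omega$ is bounded. If $|q|<1$, then $u-q\cdot x$ attains its minimum, necessarily at a point of $\Omega$. The minimum point is unique, because $u$ is convex and $D^2u>0$ in $\Omega$ by \eqref{m-low}. Hence $p:\Omega\to B_1$ is a diffeomorphism. The rest of the proof has three steps.

\smallskip
\noindent\emph{Step 1: The free boundary is Lipschitz.}
By \eqref{w} and \eqref{key}, there is a universal $c_1\in(0,1)$ such that
\begin{equation}\label{transv}
-p\cdot\nabla v\ge\tfrac12m\ge c_1|\nabla v|\qquad\text{in }\Omega\cap\{|p|^2\ge\tfrac12\}.
\end{equation}
Let $z\in\partial\Omega$ and $\theta:=p(z)$. For a universal $\rho>0$ we have $|p-\theta|\le c_1/4$ and $|p|^2\ge\frac12$ in $B_\rho(z)$. Therefore
\begin{equation}\label{cone}
-\xi\cdot\nabla v\ge\frac{c_1}2|\nabla v|\quad\text{in }B_\rho(z),\qquad\text{whenever }|\xi-\theta|\le\frac{c_1}4.
\end{equation}
Thus $v$ is monotone along a cone of directions. It follows that, in a ball around $z$ of universal radius, $\Omega$ is a Lipschitz subgraph in the direction $\theta$, with a universal constant. Moreover,
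\begin{equation}\label{cone2}
z-t\xi\in\Omega\qquad\text{if }|\xi-\theta|<\frac{c_1}4\text{ and }0<t<\frac\rho2.
\end{equation}

\smallskip
\noindent\emph{Step 2: Comparison with the torsion function.}
Let $T$ solve $LT=1$ in $\Omega$ and $T=0$ in $\Sigma$. Since $\Omega$ is bounded and Lipschitz, $T$ is H\"older continuous in $\R^n$, universally bounded, and a pointwise solution in $\Omega$; see \cite[Chapter 2]{FR}. We claim that
\begin{equation}\label{T}
cd^{2s}\le T\le Cm\qquad\text{and}\qquad|\nabla v|\le CT\qquad\text{in }\Omega.
\end{equation}
The first bound follows from the maximum principle, by comparing $T$ with the bump functions used for \eqref{m-low}. The second one is Lemma \ref{comp} with $\phi=T$. For the third, recall that $b$ is Lipschitz. Then \eqref{incr} and the maximum principle give $-\delta_kv\le C|k|T$, and we let $k\to0$.

Combining \eqref{transv} and \eqref{T},
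\begin{equation}\label{T2}
cT\le|\nabla v|\le CT\qquad\text{in }\Omega\cap\{|p|^2\ge\tfrac12\}.
\end{equation}

\smallskip
\noindent\emph{Step 3: The free boundary is $C^{1,\tau}$.}
Let $|\xi|=1$, and define $T_1:=T$ and $T_2:=MT+\partial_\xi v$. By \eqref{T}, there is a universal $M$ such that $T\le T_2\le2MT$ in $\R^n$. Both functions are continuous and vanish in $\Sigma$. Moreover, $|LT_i|\le C$ in $\Omega$ in the viscosity sense, as one sees by passing to the limit in $L\delta_kv=-\delta_kb$.

Let $z\in\partial\Omega$ and $r\ll\rho$. By \eqref{cone2} and \eqref{T}, we have $T(z+rx)\ge c(r|x|)^{2s}$ for $x$ in a cone of universal opening and $|x|<\rho/(4r)$. Hence
\[
N_i:=\int_{\R^n}\frac{T_i(z+rx)}{1+|x|^{n+2s}}\,dx\ge cr^{2s}\log\frac\rho{4r}.
\]
The functions $w_i(x):=T_i(z+rx)/N_i$ therefore satisfy $|Lw_i|\le C/\log\frac\rho{4r}$ in the rescaled domain. For a universal $r$, Theorem \ref{BH} applies. Since $1\le N_2/N_1\le2M$, we find that $\partial_\xi v/T$ is $C^\tau$ in $\overline\Omega\cap B_{r/2}(z)$.

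By \eqref{T2}, the field $\nabla v/|\nabla v|$ is then $C^\tau$ up to $\partial\Omega$. So the level sets $\{v=t\}$ are, near $z$, graphs with uniform $C^{1,\tau}$ bounds, and they converge to $\partial\Omega$ as $t\downarrow0$. We conclude that $\partial\Omega$ is $C^{1,\tau}$, and that $\nu$ is the boundary value of $-\nabla v/|\nabla v|$. By \eqref{transv}, $p\cdot\nu\ge c_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-opt}]
Here the constants may depend on $L$ and $f$. Since $\Omega$ is a bounded $C^{1,\tau}$ domain, the boundary estimate and the Hopf lemma of \cite{RS17} (see also \cite[Theorem 1.1]{RW24}) give
\[
cd^s\le T\le Cd^s\quad\text{in }\Omega.
\]
By \eqref{T}, $|\nabla v|\le Cd^s$, and so $v\le Cd^{1+s}$.

For the lower bound, let $x\in\Omega$ be close to $\partial\Omega$. Let $z\in\partial\Omega$ be a nearest point, and $\theta:=p(z)$. By \eqref{cone} and \eqref{T2}, we have $-\theta\cdot\nabla v\ge cd(x)^s$ in $B_{d(x)/2}(x)$. Thus
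\[
v(x)\ge v(x)-v\big(x+\tfrac12d(x)\theta\big)\ge cd(x)^{1+s}.
\]
Away from $\partial\Omega$ the same bound holds because $v$ is continuous and positive. Since $v\le1-|p|\le2v$, the two-sided estimate is proved.

If $u$ were $C^{2+s+\delta}$ near $z\in\partial\Omega$ for a small $\delta>0$, then $v(z)=0$ and $\nabla v(z)=0$ would give $v\le C|x-z|^{1+s+\delta}$. This contradicts the lower bound along the normal.

It remains to prove that $p\in C^{1+s}$. By Lemma \ref{mu} with $\sigma=1+s$,
\[
\mu\le C\bar d^{\,1-s}\quad\text{in }\{\bar d\le1\}.
\]
Let $y\in\Sigma$ with $r:=\bar d(y)>0$ small, and let $z\in\partial\Omega$ satisfy $|y-z|=r$. For $t:=8r/c_1$ we can write
\[
y-tp(y)=z-t\xi,\qquad\text{with}\quad|\xi-p(z)|\le C_\circ r+\frac{c_1}8<\frac{c_1}4.
\]
By \eqref{cone2} this point lies in $\Omega$, and hence $\ell(y)<t$. Now \eqref{g-int} and Lemma \ref{flow} give $g(y)\le Cr^{2-s}$. For $r\le1$ not small, this bound is trivial. We conclude by Proposition \ref{schauder} with $\alpha=s$.
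\end{proof}

\appendix
\section{Existence and uniqueness}

We construct the solution by allowing the controller to act only at discrete times. As before, $\min f=f(0)=0$.

\begin{prop}\label{exist}
There is exactly one function $u$ with Lipschitz gradient that satisfies \eqref{eq} at every point. It satisfies \eqref{basic}, with $C$ universal.
\end{prop}

\begin{proof}
\emph{Step 1: A discrete problem.}
The kernel of $P_t$ is an even probability density, with finite first moment because $2s>1$. Let $\mathcal X$ be the set of continuous $\phi$ such that $\phi-|x|$ is bounded, with the uniform distance. For $t\in(0,1)$, define
\[
\mathcal T_t\phi(x):=\inf_{y\in\R^n}\big\{(1-t)P_t\phi(y)+tf(y)+|x-y|\big\}.
\]
Since $f$ is superlinear, $\mathcal T_t$ maps $\mathcal X$ into the $1$-Lipschitz functions of $\mathcal X$. It is order preserving, and it is a contraction with factor $1-t$. Its fixed point $u_t$ belongs to every nonempty closed subset of $\mathcal X$ that is invariant under $\mathcal T_t$. We exhibit three such subsets.

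The first one is $\{\phi:\ 0\le\delta_h^2\phi\le C_\circ|h|^2\text{ for all }h\}$. Indeed, these bounds hold for $f$, and they are preserved by $P_t$, by convex combinations, and by infimal convolution with $|\cdot|$.

The second one is $\{\phi\ge|x|-C\}$, with $C$ so large that $f\ge|x|-C$. It is invariant because $P_t|\cdot|\ge|\cdot|$.

The third one is $\{\phi\le\bar u\}$, where $\bar u:=C+\frac12|x|^2$ in $B_1$ and $\bar u:=C+|x|-\frac12$ outside $B_1$. We have $P_t\bar u\le\bar u+C_1t$ with $C_1:=\|L\bar u\|_{L^\infty}$. Taking $y=x$ gives $\mathcal T_t\bar u\le\bar u$ in $\overline{B_1}$, provided that $C\ge C_1+C_\circ$. The inequality extends to $\R^n$ because $\mathcal T_t\bar u$ is $1$-Lipschitz.

Thus $u_t$ satisfies \eqref{basic}, uniformly in $t$.

\smallskip
\noindent\emph{Step 2: The limit.}
If the infimum defining $u_t(x)=\mathcal T_tu_t(x)$ is attained at $y\ne x$, then $u_t(x)\ge u_t(y)+|x-y|$, and so $|\nabla u_t(x)|=1$. Hence
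\[
\frac{u_t-P_tu_t}t+P_tu_t\le f,\qquad\text{with equality where }|\nabla u_t|<1.
\]
Along a sequence $t\to0$ we have $u_t\to u$ in $C^1_{\rm loc}$, and $u$ satisfies \eqref{basic}. By dominated convergence, $Lu_t\to Lu$ locally uniformly, and these functions are uniformly bounded. Therefore
\[
\frac{u_t-P_tu_t}t=\frac1t\int_0^tP_{t'}Lu_t\,dt'\longrightarrow Lu,\qquad P_tu_t\longrightarrow u,
\]
and $u$ solves \eqref{eq}.

\smallskip
\noindent\emph{Step 3: Uniqueness.}
Let $u_1,u_2$ be two solutions, and let $\kappa\in(0,1)$. The function $\kappa u_1-u_2$ attains its maximum at some point $x$. There $|\nabla u_2|\le\kappa<1$ and $L(\kappa u_1-u_2)\ge0$, so that
\[
(\kappa u_1-u_2)(x)\le(1+L)(\kappa u_1-u_2)(x)\le(\kappa-1)f(x)\le0.
\]
Letting $\kappa\to1$ gives $u_1\le u_2$, and the roles of $u_1$ and $u_2$ can be exchanged.
\end{proof}

\end{document}
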